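\documentclass[11pt]{report}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\qm}{q_{\max}}
\newcommand{\xm}{x_{\max}}

\begin{document}
\allowdisplaybreaks

\title{Divergence and Borel summability of the Parisi solution\\ at the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Parisi solution describes the spin glass phase of the Sherrington--Kirkpatrick model. It has no known closed form, and one standard way to compute it is to expand in the distance $\tau$ from the critical temperature.

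We continue the solution to complex $\tau$ and calculate its jump across the negative axis. We find that the Taylor coefficients of the free energy satisfy
\[
F_n\sim(-1)^{n+1}\frac{e^{-3\pi^2/8}}{\sqrt\pi}\Big(\frac{8}{\pi^2}\Big)^n\,\Gamma\big(n-\tfrac12\big),
\]
with similar formulas for the Edwards--Anderson parameter and the breaking point. These series diverge, and they are Borel summable to the true functions for small $\tau$. Their Borel transforms are holomorphic off $(-\infty,-\pi^2/8]$. The divergence and the position of the cut were conjectured by Crisanti and Rizzo in 2002.

We also show that at every temperature the Parisi measure has a real analytic density in the interior of its support. This disproves a further conjecture of the same authors.
\end{abstract}

\tableofcontents

\chapter{Introduction}

The Sherrington--Kirkpatrick (SK) model \cite{SK} is the basic mean field model of a spin glass. Its free energy $F$ is the minimum of a functional, introduced by Parisi \cite{Parisi}, over probability measures on $[0,1]$. In zero field and below the critical temperature $T=1$, the minimizer has a density on an interval $[0,\qm)$ and an atom at $\qm$. The number $\qm$ is the Edwards--Anderson parameter. The mass $\xm$ of the continuous part is the breaking point.

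None of these quantities is explicit, but all of them can be expanded formally in $\tau=1-T$. Crisanti and Rizzo \cite{CR} computed the free energy to order $30$ and obtained very accurate values by resummation. In their Section VI they made three conjectures.
\begin{enumerate}
\item The expansions in $\tau$ are only asymptotic.
\item The singularities of the Borel transform of the free energy lie on a cut from $-\infty$ to $-\pi^2/8$.
\item At any temperature the order parameter $q(x)$, the inverse of the distribution function of the minimizer, is not analytic at any $0<x<\xm$.
\end{enumerate}
They traced the expected divergence to the complex singularities of $\log\cosh$, and they gave an argument for the replica symmetric approximation, which involves a single Gaussian integral. The true solution involves a nonlinear partial differential equation with an unknown function as a coefficient, and their argument does not cover it.

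Our aim is to find the exact growth of the coefficients. Write $A=\pi^2/8$, and let $F_n$, $q_n$ and $x_n$ be the coefficients of $\tau^n$ in $F$, $\qm$ and $\xm$. We will prove that
\begin{equation}\label{main}
\begin{aligned}
F_n&\sim(-1)^{n+1}\frac{e^{-3A}}{\sqrt\pi}\,A^{-n}\,\Gamma\big(n-\tfrac12\big),\\
q_n&\sim(-1)^{n}\frac{e^{-3A}}{3\sqrt\pi}\,A^{-n-2}\,\Gamma\big(n+\tfrac72\big),\\
x_n&\sim(-1)^{n+1}\frac{2e^{-3A}}{15\sqrt\pi}\,A^{-n-3}\,\Gamma\big(n+\tfrac{11}2\big).
\end{aligned}
\end{equation}
This proves the first conjecture for these three series. We will also prove the second conjecture and disprove the third.

Chapter \ref{background} gives the definitions and the results we quote. The main ones are the Parisi formula, proved by Guerra \cite{Guerra} and Talagrand \cite{Talagrand}, and the description of its minimizer by Jagannath and Tobasco \cite{JT} and Chen \cite{Chen}.

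Chapter \ref{complex} solves the equations for the minimizer when $\tau$ is small and $|\arg\tau|<3\pi/2$. The equations are those of Sommers \cite{Sommers} and \cite{CR}. For real $\tau$ the shape of the minimizer is already known. Zhou \cite{Zhou} proved that its support is an interval near the critical temperature, and Lopatto \cite{Lopatto} proved this at all temperatures below it. What we need, and add, is holomorphic dependence on $\tau$ in a wide sector.

The next two chapters compare the continuations to $\arg\tau=\pi$ and $\arg\tau=-\pi$. Chapter \ref{first} holds the order parameter fixed and shows that the difference is given, to leading order, by one Gaussian integral. Chapter \ref{second} shows that self-consistency does not cancel this term.

Chapter \ref{radius} converts the jump into \eqref{main} by a dispersion relation, as Simon \cite{Simon} and Bender and Wu \cite{BW} did for the anharmonic oscillator. It also proves Borel summability and locates the singularities of the Borel transforms. The full statement is Theorem \ref{main thm}.

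Chapter \ref{overlap} treats the third conjecture. Auffinger and Chen \cite{AC1} proved that the minimizer has a $C^\infty$ density on any open interval in its support. We show that this density is real analytic. We do not decide what happens at the two endpoints.

\chapter{Background}\label{background}

\section{Series}

\begin{definition}
Let $G$ be smooth on an interval $[0,\tau_0)$, with Taylor series $\sum G_n\tau^n$ at $0$. Its \emph{Borel transform} is $\widehat G(\zeta)=\sum G_n\zeta^n/n!$. We say that $G$ is the \emph{Borel sum} of its series if $\widehat G$ converges near $0$, continues analytically along the positive axis with at most exponential growth, and
\[
G(\tau)=\frac1\tau\int_0^\infty e^{-\zeta/\tau}\,\widehat G(\zeta)\,d\zeta
\]
for all small $\tau>0$.
\end{definition}

A function holomorphic at $0$ is the Borel sum of its series, and its Borel transform is entire of exponential type.

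\section{The Parisi formula}

Let the $g_{ij}$ be independent standard Gaussians. The free energy at inverse temperature $\beta=1/T$ is
\[
F(\beta)=\lim_{N\to\infty}\frac1N\,\E\log\sum_{\sigma\in\{\pm1\}^N}\exp\Big(\frac{\beta}{\sqrt N}\sum_{i<j}g_{ij}\sigma_i\sigma_j\Big).
\]
The function called the free energy in \cite{CR} is $-(1-\tau)F$.

For a probability measure $\mu$ on $[0,1]$ put $x(q)=\mu([0,q])$. Let $\Phi(q,y)$ and $X_q$ solve
\begin{gather*}
\Phi_q+\frac{\beta^2}{2}\big(\Phi_{yy}+x(q)\Phi_y^2\big)=0,\qquad \Phi(1,y)=\log\cosh y,\\
dX_q=\beta^2x(q)\Phi_y(q,X_q)\,dq+\beta\,dB_q,\qquad X_0=0,
\end{gather*}
where $B$ is a Brownian motion. Here $\Phi$ is the unique weak solution with $\Phi_y$ bounded. Its $y$-derivatives of positive order are bounded and continuous, and $|\Phi_y|\le1$ and $\Phi_{yy}>0$; see \cite{AC1,JT}. Define
\[
\mathcal P(\mu)=\log2+\Phi(0,0)-\frac{\beta^2}2\int_0^1q\,x(q)\,dq,\qquad Q_\mu(q)=\E\,\Phi_y(q,X_q)^2 .
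\]

\begin{thm}\label{known}
\begin{enumerate}
\item \cite{Guerra,Talagrand,AC2} We have $F(\beta)=\min_\mu\mathcal P(\mu)$, and the minimizer $\mu_\beta$ is unique.
\item \cite[Proposition 1.1]{JT}, \cite{Chen} A measure $\mu$ equals $\mu_\beta$ if and only if it is carried by the set where $q\mapsto\int_q^1(Q_\mu(r)-r)\,dr$ is minimal. In that case $Q_\mu(q)=q$ on the support.
\item \cite{AC1} The measure $\mu_\beta$ has a smooth density on every open interval in its support.
\item \cite{Lopatto} For every $\beta>1$ the support of $\mu_\beta$ is an interval starting at $0$.
\end{enumerate}
\end{thm}

Parts 3 and 4 are used only in Chapter \ref{overlap}. We set
\[
\qm=\max\operatorname{supp}\mu_\beta,\qquad \xm=\mu_\beta([0,\qm)),\qquad W=F-\log2-\frac{\beta^2}4 .
\]
Since $\beta=1/(1-\tau)$, the difference $F-W$ is holomorphic at $\tau=0$.

\chapter{The Parisi equations at complex temperature}\label{complex}

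\section{Setup}

Our parameter will be $z=\beta^2\qm$ rather than $\beta$, and we write $q=s\qm$ and $\alpha(s)=x(q)$ for $0\le s<1$. The equations for $\alpha$ then involve only $z$, and $\beta$ can be recovered at the end. We let $z$ range over the Riemann surface of the logarithm.

Fix $0<\delta<\pi/12$. Constants may depend on $\delta$ throughout.

\begin{definition}
The pair $(\theta,z)$ is \emph{admissible} if $|\theta|<\pi/2-\delta$ and $|\arg z-2\theta|<\pi/2-\delta$. For $0<w<\pi/2$ let
\[
S(\theta,w)=\{y\in\C:\ |\Im(e^{-i\theta}y)|<w\cos\theta\},
\]
and let $\|\cdot\|_w$ be the supremum norm on this strip. For $f$ holomorphic on the strip and of at most linear growth put
\[
P_tf(y)=\int_{e^{i\theta}\R}\frac{e^{-a^2/2tz}}{\sqrt{2\pi tz}}\,f(y+a)\,da .
\]
\end{definition}

Every $z$ with $|\arg z|<3\pi/2-3\delta$ is admissible for an interval of $\theta$. The strip meets the imaginary axis in $(-iw,iw)$. So $\log\cosh$ is holomorphic on it, and $\|\tanh\|_w\le C/(\pi/2-w)$.

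The operators $P_t$ solve $\partial_t=\frac z2\partial_y^2$ and commute with $\partial_y$. Taking absolute values in the kernel gives
\begin{equation}\label{heat}
\|P_tf\|_w\le C\|f\|_w,\qquad \|\partial_yP_tf\|_w\le C(t|z|)^{-1/2}\|f\|_w ,
\end{equation}
with $C$ independent of $w$.

\section{A given order parameter}

Let $\alpha:[0,1]\to\C$ be continuous, let $g$ be bounded and holomorphic on $S(\theta,w)$, and let $0\le t\le1$. Consider
\begin{align}
m(s)&=P_{1-s}\tanh+\frac z2\int_s^1\alpha(r)\,\partial_yP_{r-s}[m(r)^2]\,dr,\label{m eq}\\
u(s)&=P_{t-s}\,g+z\int_s^t\alpha(r)\,P_{r-s}[m(r)u_y(r)]\,dr,\label{u eq}\\
\phi(s)&=P_{1-s}\log\cosh+\frac z2\int_s^1\alpha(r)\,P_{r-s}[m(r)^2]\,dr.\label{phi eq}
\end{align}

\begin{lemma}\label{exist}
There are $c,C>0$, independent of $w$, with the following property. If
$|z|^{1/2}\|\alpha\|_\infty\|\tanh\|_w\le c$, then \eqref{m eq} and \eqref{u eq} have unique solutions with
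\[
\|m(s)\|_w\le C\|\tanh\|_w,\qquad \|u(s)\|_w+((t-s)|z|)^{1/2}\|u_y(s)\|_w\le C\|g\|_w .
\]
\end{lemma}

\begin{proof}
Use as norms the suprema over $s$ of the two left hand sides. The integrals $\int_s^1(r-s)^{-1/2}dr$ and $\int_s^t(r-s)^{-1/2}(t-r)^{-1/2}dr$ are bounded. So by \eqref{heat}, on the indicated balls, the integral terms of both equations have Lipschitz constant $O(|z|^{1/2}\|\alpha\|_\infty\|\tanh\|_w)$. For $c$ small Picard iteration converges.
\end{proof}

The iterates do not depend on $w$, so the solutions on strips of different widths agree. The iteration also shows that $m$ is odd in $y$. By Cauchy's estimate all $y$-derivatives are bounded on any narrower strip, so the solutions are classical. With
\[
\Omega=\partial_s+\frac z2\partial_y^2+z\alpha m\,\partial_y
\]
we have $\Omega m=\Omega u=0$, $\phi_y=m$, and $\phi_s+\frac z2(\phi_{yy}+\alpha\phi_y^2)=0$.

\begin{definition}
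Let $E_t[g]=u(0,0)$, the value of $u$ at $s=0$, $y=0$.
\end{definition}

The functional $E_t$ replaces the expectation over $X$. When its argument depends on $s$, we evaluate the argument at $s=t$. It obeys It\^o's formula.

\begin{lemma}\label{ito}
Let $f$ and $\partial_sf$ be bounded and continuous on $[0,t]\times S(\theta,w)$ and holomorphic in $y$. Then
\[
E_t[f]=f(0,0)+\int_0^tE_s[\Omega f]\,ds .
\]
\end{lemma}

\begin{proof}
Work on a narrower strip and write $U_{s,t}g=u(s)$. Add the term $-\int_s^tP_{r-s}[\Omega f(r)]\,dr$ to the right hand side of \eqref{u eq} and take $g=f(t)$. By Duhamel's formula $f(s)$ solves the resulting equation. By Fubini's theorem so does $U_{s,t}f(t)-\int_s^tU_{s,r}[\Omega f(r)]\,dr$. They agree by uniqueness, and we evaluate at $(0,0)$.
\end{proof}

Differentiating $\Omega m=0$ in $y$ and using $\Omega(f^2)=2f\Omega f+zf_y^2$ gives
\begin{equation}\label{identities}
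\begin{gathered}
\Omega(m^2)=zm_y^2,\qquad \Omega(m_y^2)=z(m_{yy}^2-2\alpha m_y^3),\\
\Omega(m_{yy}^2)=z(m_{yyy}^2-6\alpha m_ym_{yy}^2).
\end{gathered}
\end{equation}

Next we need to know how the solutions depend on $\alpha$. Part 4 below is the computation of the first variation in \cite{JT}, carried over to complex $z$.

\begin{lemma}\label{lip}
Fix $w\le1$. Let $|z|$ be small, let $\|\alpha\|_\infty,\|\tilde\alpha\|_\infty\le1$, and put $\ell=\int_0^1|\tilde\alpha-\alpha|\,ds$. Mark the objects built from $\tilde\alpha$ with a tilde. Then
\begin{enumerate}
\item $\|m(s)-\tanh\|_w\le C|z|$ and $\|\tilde m(s)-m(s)\|_w\le C|z|\ell$,
\item $|E_t[g]-g(0)|\le C|z|\,\|g\|_w$,
\item $|\tilde E_t[g]-E_t[g]|\le C|z|^2\ell\,\|g\|_w$,
\item $\displaystyle\tilde\phi(0,0)-\phi(0,0)=\frac z2\int_0^1(\tilde\alpha-\alpha)E_s[m^2]\,ds+O(\ell^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{exist} with width $3/2$. The derivatives of $m$ and $\tilde m$ are then bounded on $S(\theta,w)$. So $\partial_sm=O(z)$, which gives the first bound. Also
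\[
\tilde m(s)-m(s)=\frac z2\int_s^1\Big((\tilde\alpha-\alpha)P_{r-s}[\partial_y(\tilde m^2)]+\alpha\,\partial_yP_{r-s}[\tilde m^2-m^2]\Big)dr .
\]
The first term is $O(|z|\ell)$. The second is $O(|z|^{1/2}\sup_r\|\tilde m-m\|_w)$ and can be absorbed. This proves part 1.

Part 2 is Lemma \ref{ito} with $f=g$, together with Cauchy's estimate.

For part 3 apply Lemma \ref{ito} for $\tilde E$ to $f=u$. This gives
\[
\tilde E_t[g]-E_t[g]=z\int_0^t\tilde E_s\big[(\tilde\alpha\tilde m-\alpha m)u_y\big]\,ds .
\]
On a narrower strip the bracket is $O\big((|\tilde\alpha(s)-\alpha(s)|+\ell)\|g\|_w\big)$. It vanishes at $y=0$ because $m$ and $\tilde m$ are odd. So part 2 supplies the second factor of $z$.

For part 4, subtracting the two differential equations gives
\[
\Omega(\tilde\phi-\phi)=-\frac z2\big((\tilde\alpha-\alpha)\tilde m^2+\alpha(\tilde m-m)^2\big).
\]
The function $\tilde\phi-\phi$ is bounded and vanishes at $s=1$. Now use Lemma \ref{ito} and part 1.
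\end{proof}

\section{The self-consistent order parameter}

The condition $Q_\mu(q)=q$ says that $E_s[m^2]$ is linear in $s$. By \eqref{identities} this means that $\alpha$ is a fixed point of
\[
\T(\alpha)(s)=\frac{E_s[m_{yy}^2]}{2E_s[m_y^3]} .
\]

\begin{prop}\label{fixed}
For $(\theta,z)$ admissible and $|z|$ small, $\T$ has a unique fixed point $\alpha$ in the unit ball of $C([0,1],\C)$. It satisfies $\alpha(0)=0$ and $\alpha'(s)=2z+O(z^2)$.

For this $\alpha$ and any polynomial $g$ in $\tanh$, the numbers $\alpha(s)$, $\phi(0,0)$ and $E_1[g]$ do not depend on $\theta$. They are holomorphic in $z$, and they are conjugated when $z$ is.
\end{prop}

\begin{proof}
By Lemma \ref{lip}, for every $\alpha$ in the ball
\begin{equation}\label{num den}
E_s[m_{yy}^2]=O(z),\qquad E_s[m_y^3]=1+O(z).
\end{equation}
Both are continuous in $s$ by Lemma \ref{ito}. So $\T$ preserves the ball. Parts 1 and 3 of Lemma \ref{lip} give
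\begin{equation}\label{contract}
\|\T(\tilde\alpha)-\T(\alpha)\|_\infty\le C|z|\int_0^1|\tilde\alpha-\alpha|\,ds ,
\end{equation}
so $\T$ is a contraction.

We have $\alpha(0)=0$ since $m_{yy}$ is odd. By Lemma \ref{ito} and \eqref{identities}, the derivative of $E_s[m_{yy}^2]$ is $z\tanh'''(0)^2+O(z^2)=4z+O(z^2)$. The derivative of $E_s[m_y^3]$ is $O(z)$. This gives the formula for $\alpha'$.

Now substitute $y=\lambda\eta$, with $\lambda$ in a small complex neighborhood of $e^{i\theta}$ and $\eta$ in a fixed narrow horizontal strip. This is the same construction with angle $\arg\lambda$. In the variable $\eta$ the contour is the real axis, the variance is $tz/\lambda^2$, and the terminal value is $\tanh(\lambda\eta)$. All the iterates are therefore holomorphic in $(\lambda,z)$, and so are their uniform limits.

Multiplying $\lambda$ by a positive number changes only the width of the strip, and so leaves our numbers unchanged. A holomorphic function of $\lambda$ which is constant along rays is constant. This proves independence of $\theta$. Finally, replacing $(\theta,z)$ by $(-\theta,\bar z)$ conjugates the whole construction.
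\end{proof}

\begin{definition}\label{functions}
With $\alpha$ the fixed point, let
\begin{gather*}
\kappa(z)=E_1[\sech^4],\qquad V(z)=\frac{z^2}4\Big(1-2\int_0^1s\,\alpha(s)\,ds\Big),\\
W(z)=\phi(0,0)-\frac z2+\kappa V,\qquad \qm(z)=\kappa z,\qquad \xm(z)=\alpha(1).
\end{gather*}
\end{definition}

The next section justifies the last three names. By Lemma \ref{ito} and \eqref{identities} the function $E_s[m_y^2]$ is constant, and its value at $s=1$ is $\kappa$. Hence
\begin{equation}\label{stationary}
E_s[m^2]=\kappa zs .
\end{equation}
At $s=1$ we have $m_{yy}^2=4\sech^4-4\sech^6$, so
\begin{equation}\label{xmax}
\xm=\frac{2\kappa}{E_1[\sech^6]}-2 .
\end{equation}

We will need $\kappa$ to second order. Take $g=\sech^4$, for which $g''(0)=-4$ and $g''''(0)=56$. Since $\alpha=O(z)$ and $E_s[mg']=O(z)$, two applications of Lemma \ref{ito} give
\begin{equation}\label{kappa}
\kappa=1+\frac z2\int_0^1\Big(g''(0)+\frac{zs}2g''''(0)\Big)ds+O(z^3)=1-2z+7z^2+O(z^3).
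\end{equation}
Note also that $W$, $\qm$ and $\xm$ are $O(z)$. For $W$ this holds because $\phi(1,0)=0$ and $\phi_s=O(z)$.

\section{Return to real temperature}

\begin{prop}\label{real}
Let $z>0$ be small and $\beta=\kappa(z)^{-1/2}$. Then $W(z)$, $\qm(z)$ and $\xm(z)$ are the quantities of the same names in Chapter \ref{background}. Moreover, for all $z$ in the sector,
\begin{equation}\label{envelope}
W'(z)=V(z)\,\kappa'(z).
\end{equation}
\end{prop}

\begin{proof}
Take $\theta=0$ and write $q_*=\kappa z$. By Proposition \ref{fixed}, $\alpha$ is real and strictly increasing, with $\alpha(0)=0$ and $\alpha(1)<1$. So there is a probability measure $\mu$ with $x(sq_*)=\alpha(s)$ for $s<1$ and $x(q_*)=1$. For this measure
\[
\Phi(q,y)=\log\cosh y+\frac{\beta^2(1-q)}2\quad(q\ge q_*),\qquad \Phi(sq_*,y)=\phi(s,y)+\frac{\beta^2-z}2 .
\]
Substituting in the Parisi functional gives
\begin{equation}\label{value}
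\mathcal P(\mu)=\log2+\frac{\beta^2}4+\phi(0,0)-\frac z2+\beta^{-2}V .
\end{equation}

We must check that $\mu=\mu_\beta$. The usual It\^o formula gives $E_s[g]=\E\,g(X_{sq_*})$. So \eqref{stationary} says that $Q_\mu(q)=q$ on $[0,q_*]$. For $q\ge q_*$ put $\psi(q)=\E\sech^4X_q$. Then
\[
Q_\mu'=\beta^2\psi,\qquad \psi(q_*)=\beta^{-2},\qquad \psi'=\beta^2\,\E\big[4\sech^4X_q-6\sech^6X_q\big].
\]
We may assume $1\le\beta^2\le2$, so that the drift of $X$ is bounded by $2$. Hence $\E X_q^2\le Cq$, and there is a $q_0>0$, independent of $z$, with $\psi'<0$ on $[q_*,q_0]$.

For $q\ge q_0$ we have $\mathbb P(|X_q|\ge1)\ge\mathbb P(|B_{q_0}|\ge3)$. So $\psi(q)\le1-c$ with $c>0$ independent of $z$, and this is less than $\beta^{-2}$ when $z$ is small.

Thus $Q_\mu'\le1$ and $Q_\mu(q)\le q$ on $[q_*,1]$. The function $\int_q^1(Q_\mu(r)-r)\,dr$ is therefore constant on $[0,q_*]$ and nondecreasing afterwards. By Theorem \ref{known}, $\mu=\mu_\beta$.

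For \eqref{envelope}, let $z_1>0$ be near $z$ and put $\beta_1=\kappa(z_1)^{-1/2}$. Keep $z$ and $\alpha$, but build the measure with $q_*=z/\beta_1^2$. Then \eqref{value} holds at $\beta_1$, and the Parisi formula gives
\[
W(z_1)\le W(z)+(\kappa(z_1)-\kappa(z))V(z).
\]
There is equality at $z_1=z$, so the two sides have the same derivative there. The identity extends to complex $z$ by analytic continuation.
\end{proof}

\begin{thm}\label{sector}
For each small $\delta>0$ the functions $W$, $\qm$ and $\xm$ of $\tau$ extend holomorphically to a sector $|\arg\tau|<3\pi/2-4\delta$, $0<|\tau|<\tau_\delta$. They are $O(\tau)$ there.
\end{thm}

\begin{proof}
By \eqref{kappa}, $\tau=1-\sqrt\kappa=z-3z^2+O(z^3)$. In the coordinate $\log z$ this map is defined on a half strip and differs from the identity by $O(z)$. By Cauchy's estimate and the contraction principle it has a holomorphic inverse on a slightly smaller half strip. The inverse satisfies
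\begin{equation}\label{z of tau}
z(\tau)=\tau+3\tau^2+O(\tau^3).
\end{equation}
Compose the functions of Definition \ref{functions} with it and use Proposition \ref{real}.
\end{proof}

\chapter{The first jump}\label{first}

In this chapter $z=-\epsilon^2$ with $\epsilon>0$ small. A superscript $\pm$ refers to the admissible choice $\arg z=\pm\pi$, $\theta=\pm\pi/3$. We fix one continuous function $\alpha$ with $\|\alpha\|_\infty\le C|z|$ and use it for both signs. The symbol $\Delta$ denotes the $+$ value minus the $-$ value.

\section{Pairs}

Put
\[
y=i\epsilon\eta,\qquad R=\frac{\pi}{2\epsilon},\qquad \rho=e^{-R^2/2}=e^{-A/|z|},\qquad \gamma_t(a)=\frac{e^{-a^2/2t}}{\sqrt{2\pi t}} .
\]
A prime now denotes $\partial_\eta$. The poles of $\tanh y=i\tan\epsilon\eta$ are at the odd multiples of $R$. We take $w=\pi/2-\epsilon/R$, so that the two strips become
\[
S^\pm=\big\{\eta:\ |\Im(e^{\pm i\pi/6}\eta)|<\tfrac12(R-R^{-1})\big\}.
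\]
They stay at distance $1/(2R)$ from $\pm R$ and at distance at least $R$ from the other poles. Both contain the real interval $[-L,L]$, where $L=R-2/R$. The heat operators are
\[
P_t^\pm f(\eta)=\int_{e^{\mp i\pi/6}\R}\gamma_t(a)f(\eta+a)\,da .
\]
On $S^\pm$ we have $|\tanh y|\le CR^2$. So $|z|^{1/2}\|\alpha\|_\infty\|\tanh\|_w=O(1/R)$, and Lemma \ref{exist} applies.

We need a norm which records both the size of two functions and the much smaller size of their difference.

\begin{definition}
A \emph{pair} $f=(f^+,f^-)$ consists of bounded holomorphic functions on $S^+$ and $S^-$. Products, derivatives and $P_t$ act on each component. Let $\|f\|=\sup|f^+|+\sup|f^-|$. For real $\eta$ let
\[
Df(\eta)=\begin{cases}|\Delta f(\eta)|&|\eta|\le L,\\ \|f\|&|\eta|>L,\end{cases}\qquad \omega_s(\eta)=e^{-R|\eta|+R^2s/2}.
\]
For $0\le s\le1$ define
\[
M_s(f)=\|f\|+\frac R\rho\int_\R Df(\eta)\,\omega_s(\eta)\,d\eta .
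\]
Finally let $\|f\|^{(k)}=\sum_{j\le k}R^{-j}\|f^{(j)}\|$ and $M_s^{(k)}(f)=\sum_{j\le k}R^{-j}M_s(f^{(j)})$.
\end{definition}

\begin{lemma}\label{pairs}
For $s+t\le1$, with constants independent of $R$,
\begin{enumerate}
\item $M_s(f)\le C\|f\|$ if $\Delta f=0$ on $[-L,L]$,
\item $M_s(fg)\le C\big(\|f\|M_s(g)+M_s(f)\|g\|\big)$,
\item $M_s(P_tf)\le CM_{s+t}(f)$ and $M_s((P_tf)')\le C(R+t^{-1/2})M_{s+t}(f)$,
\item $|\Delta P_sf(0)|\le Cs^{-1/2}R^{-1}\rho\,M_s(f)$.
\end{enumerate}
Parts 1 to 3 also hold for the norms with superscript $(k)$, with constants depending on $k$.
\end{lemma}

\begin{proof}
We have $\int_{|\eta|>L}\omega_s\le2e^2\rho/R$. So the region $|\eta|>L$ always contributes at most $C\|f\|$ to $M_s(f)$. This gives part 1. Part 2 follows from $D(fg)\le\|f\|\,Dg+\|g\|\,Df$.

For part 3 let $\eta\in[-L,L]$ and write $P^\pm_tf^\pm(\eta)=\int\gamma_t(a-\eta)f^\pm(a)\,da$. Inside $S^\pm$ deform the contour to the segment $[-L,L]$ together with the rays $L+re^{\mp i\pi/6}$ and $-L-re^{\mp i\pi/6}$, $r\ge0$. The segment is common to both signs, so there only $\Delta f$ enters the difference. On the right hand ray put $h=L-\eta\ge0$. Then
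\[
\Re(a-\eta)^2=h^2+\sqrt3\,hr+\frac{r^2}2\ge\Big(h+\frac r{\sqrt2}\Big)^2,\qquad |a-\eta|\le\sqrt2\Big(h+\frac r{\sqrt2}\Big).
\]
So the integrals of $|\gamma_t|$ and $|\gamma_t'|$ along this ray are at most twice their integrals along $[L,\infty)$. The left hand ray is the same. Hence on $[-L,L]$
\begin{equation}\label{pointwise}
|\Delta P_tf|\le2\,\gamma_t*Df,\qquad |\Delta(P_tf)'|\le2\,|\gamma_t'|*Df .
\end{equation}

Now $\omega_s(\eta)\le\omega_s(a)e^{R|a-\eta|}$, and completing the square gives
\[
\int_\R\gamma_t(a)e^{R|a|}da\le2e^{R^2t/2},\qquad \int_\R|\gamma_t'(a)|e^{R|a|}da\le2(R+t^{-1/2})e^{R^2t/2}.
\]
Since $\omega_se^{R^2t/2}=\omega_{s+t}$, this bounds the integrals over $[-L,L]$ as required. The supremum norms, and hence the region $|\eta|>L$, are covered by \eqref{heat}.

Part 4 follows from \eqref{pointwise} at $\eta=0$. Indeed $a^2/2s\ge R|a|-R^2s/2$, so $\gamma_s\le(2\pi s)^{-1/2}\omega_s$.

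The last statement follows from Leibniz' rule and the fact that $P_t$ commutes with derivatives.
\end{proof}

\section{Estimates for the solutions}

Let $v=\phi'=i\epsilon m$, so that $v(1)=-\epsilon\tan\epsilon\eta$. Equations \eqref{m eq} and \eqref{u eq} become
\begin{align}
v(s)&=P_{1-s}v(1)+\frac12\int_s^1\alpha(r)\,(P_{r-s}[v(r)^2])'\,dr,\label{v eq}\\
u(s)&=P_{t-s}\,g+\int_s^t\alpha(r)\,P_{r-s}[v(r)u'(r)]\,dr .\label{u eta}
\end{align}

\begin{lemma}\label{bounds}
Fix $k$ and let $g$ be a pair with $\|g\|^{(k)}$ finite. For $R$ large,
\begin{gather}
M_s^{(k)}(v(s))\le CR,\qquad M_s^{(k)}(u(s))\le CM_t^{(k)}(g),\label{M bounds}\\
\|v(s)\|\le\frac{C\log R}{\sqrt{1-s}},\qquad \|v'(s)\|^{(k)}\le\frac{CR}{\sqrt{1-s}},\qquad \|u'(s)\|\le\frac{C\|g\|}{\sqrt{t-s}} .\label{smoothing}
\end{gather}
\end{lemma}

\begin{proof}
The distance to the poles gives $\|v(1)\|^{(k)}\le CR$. Since $|\alpha|\le CR^{-2}$, the iteration for \eqref{v eq} contracts in the norm $\sup_s\|\cdot\|^{(k)}$, with factor $O(1/R)$. So $\|v(s)\|^{(k)}\le CR$.

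The two components of $v(1)$ agree on $[-L,L]$. Lemma \ref{pairs} therefore gives
\[
M_s^{(k)}(v(s))\le CR+CR^{-2}\int_s^1\big(R+(r-s)^{-1/2}\big)\,R\,M_r^{(k)}(v(r))\,dr .
\]
The kernel is at most $C(r-s)^{-1/2}$, so Gronwall's lemma gives the first bound in \eqref{M bounds}.

For the second write $vu'=(vu)'-v'u$. We know that $M^{(k)}_r(v)\le CR$ and, using $k+1$ in place of $k$, that $M^{(k)}_r(v')\le CR^2$. So
\[
M_s^{(k)}(u(s))\le CM_t^{(k)}(g)+C\int_s^t(r-s)^{-1/2}M_r^{(k)}(u(r))\,dr .
\]
The same inequality relates successive Picard iterates, so these norms are finite and Gronwall's lemma applies again.

Now consider \eqref{smoothing}. The integral in \eqref{v eq} has norm $O(R^{-2}R^2)=O(1)$. Its derivative is $\int\alpha\,(P_{r-s}[vv'])'\,dr$, which is $O(R^{-2}R^3)=O(R)$ in the norm $\|\cdot\|^{(k)}$. With \eqref{heat} this gives the second bound.

For the first bound note that $|v(1,\eta)|\le C(1+|\eta-R|^{-1}+|\eta+R|^{-1})$ on $S^\pm$. On a line of integration this function is bounded except within distance $1$ of $\pm R$, and its integral over that part is $O(\log R)$. The kernel of $P_{1-s}$ is bounded by $(1-s)^{-1/2}$ and has bounded total mass. So $\|P_{1-s}v(1)\|\le C(1-s)^{-1/2}\log R$.

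The third bound is contained in Lemma \ref{exist}.
\end{proof}

\section{Reduction to Gaussian integrals}

The bounds \eqref{smoothing} gain almost a factor of $R$ over \eqref{M bounds}, at the price of an integrable singularity in $s$. This is enough to make the nonlinear terms negligible.

\begin{prop}\label{reduction}
Let $g$ be a fixed polynomial of degree $k$ in $\tanh y$. Then
\begin{align}
\Delta\phi(0,0)&=\Delta P_1[\log\cosh](0)+O(R^{-2}\rho\log R),\label{red phi}\\
\Delta E_1[g]&=\Delta P_1g(0)+O(R^{2k-2}\rho\log R),\label{red g}\\
\int_0^1|\Delta\T(\alpha)(t)|\,dt&=O(R^{10}\rho).\label{red T}
\end{align}
\end{prop}

\begin{proof}
For any family of pairs $f(s)$, part 4 of Lemma \ref{pairs} gives
\begin{equation}\label{source}
\Big|\Delta\int_0^t\alpha(s)P_s[f(s)](0)\,ds\Big|\le CR^{-3}\rho\int_0^ts^{-1/2}M_s(f(s))\,ds .
\end{equation}

In \eqref{phi eq} we have $f=v^2/2$. By Lemmas \ref{pairs} and \ref{bounds}, $M_s(v^2)\le C(1-s)^{-1/2}R\log R$. This proves \eqref{red phi}.

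In \eqref{u eta} we have $f=vu'$. For the given $g$ we have $M_1^{(1)}(g)\le CR^{2k}$ by part 1 of Lemma \ref{pairs}. So
\[
M_s(vu')\le C\big(\|v\|M_s(u')+M_s(v)\|u'\|\big)\le C(1-s)^{-1/2}R^{2k+1}\log R .
\]
This proves \eqref{red g}.

Now let $g$ be an arbitrary pair given at time $t$. By \eqref{M bounds} alone, $M_s(vu')\le CR^2M_t^{(1)}(g)$. So \eqref{source} and part 4 of Lemma \ref{pairs} give
\[
|\Delta E_t[g]|\le Ct^{-1/2}R^{-1}\rho\,M_t^{(1)}(g).
\]
We apply this to $m_{yy}^2=-\epsilon^{-6}(v'')^2$ and $m_y^3=-\epsilon^{-6}(v')^3$. Use \eqref{smoothing} on one of the factors that are measured in the supremum norm, and \eqref{M bounds} on the rest. This gives
\begin{align*}
M_t^{(1)}\big((v'')^2\big)&\le C\|v''\|^{(1)}M_t^{(1)}(v'')\le CR^5(1-t)^{-1/2},\\
M_t^{(1)}\big((v')^3\big)&\le C\big(\|v'\|^{(1)}\big)^2M_t^{(1)}(v')\le CR^5(1-t)^{-1/2}.
\end{align*}
So the numerator and the denominator of $\T(\alpha)(t)$ both jump by $O(R^{10}\rho\,(t(1-t))^{-1/2})$. Together with \eqref{num den} this proves \eqref{red T}.
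\end{proof}

It remains to calculate the Gaussian integrals.

\begin{lemma}\label{gauss}
Up to factors $1+O(R^{-2})$, for fixed even $k\ge2$,
\[
\frac1{2i}\Delta P_1[\log\cosh](0)=\sqrt{2\pi}\,R^{-1}\rho,\qquad \frac1{2i}\Delta P_1[\sech^k](0)=-\frac{\sqrt{2\pi}}{(k-1)!}\,\epsilon^{-k}R^{k-1}\rho .
\]
\end{lemma}

\begin{proof}
The functions are even. So each jump is twice the integral along the ray $\arg\eta=-\pi/6$ minus twice the integral along $\arg\eta=\pi/6$.

For $\sech^ky=\sec^k\epsilon\eta$ this is $4\pi i$ times the sum of the residues of $\gamma_1(\eta)\sec^k\epsilon\eta$ at $R,3R,\dots$. Up to a factor $1+O(R^{-2})$ the residue at $R$ is
\[
\frac{\epsilon^{-k}\gamma_1^{(k-1)}(R)}{(k-1)!}=-\frac{\epsilon^{-k}R^{k-1}\rho}{(k-1)!\sqrt{2\pi}}\big(1+O(R^{-2})\big).
\]
The other residues add up to $O(\rho^2)$.

For $\log\cos\epsilon\eta$ move both rays to the positive axis. On the lower side the imaginary part increases by $\pi$ at each zero of the cosine, and on the upper side it decreases by $\pi$. So the jump is $4\pi i\sum_{j\ge0}\int_{(2j+1)R}^\infty\gamma_1$. The usual Gaussian tail estimate finishes the proof.
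\end{proof}

\chapter{The second jump}\label{second}

We now let each side of the cut have its own fixed point $\alpha^\pm$. By Proposition \ref{fixed} the two values of each function in Definition \ref{functions} are complex conjugates. So each jump is $2i$ times the imaginary part of the $+$ value.

\section{At fixed $z$}

\begin{prop}\label{fixed z}
Let $z=-\epsilon^2$. Then $\ell=\int_0^1|\alpha^+-\alpha^-|\,ds=O(R^{10}\rho)$. Up to factors $1+O(R^{-1}\log R)$,
\begin{gather*}
\Im\kappa^+=-\frac{\sqrt{2\pi}}6\,\epsilon^{-4}R^3\rho,\qquad \Im\xm^+=\frac{\sqrt{2\pi}}{60}\,\epsilon^{-6}R^5\rho,\\
\Im W^+-V^+\Im\kappa^+=\sqrt{2\pi}\,R^{-1}\rho .
\end{gather*}
\end{prop}

\begin{proof}
We cross the cut in two steps. First we change the sign while keeping $\alpha=\alpha^+$, which is the situation of Chapter \ref{first}. Then, on the $-$ side, we replace $\alpha^+$ by $\alpha^-$ using Lemma \ref{lip}.

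For the order parameter,
\[
\alpha^+-\alpha^-=\Delta\T(\alpha^+)+\big(\T^-(\alpha^+)-\T^-(\alpha^-)\big).
\]
So \eqref{red T} and \eqref{contract} give $\ell\le CR^{10}\rho+C|z|\ell$. This is the first claim.

For $E_1[\sech^k]$ the second step costs $O(|z|^2\ell)=O(R^6\rho)$, by part 3 of Lemma \ref{lip}. The first step is given by \eqref{red g} and Lemma \ref{gauss}, and has size $R^{2k-1}\rho$. So for $k=4$ and $k=6$
\[
\Im E_1^+[\sech^k]=-\frac{\sqrt{2\pi}}{(k-1)!}\,\epsilon^{-k}R^{k-1}\rho\,\big(1+O(R^{-1}\log R)\big).
\]
The case $k=4$ is the formula for $\kappa$. By \eqref{xmax},
\[
\Im\xm^+=-2\Im E_1^+[\sech^6]\,(1+O(z))+O(R^7\rho),
\]
which gives the formula for $\xm$.

For $W$ the second step must be treated exactly to first order. Apply part 4 of Lemma \ref{lip} with base point $\alpha^-$, and use \eqref{stationary}. The contribution of the second step to the jump of $\phi(0,0)$ is
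\[
\frac{\kappa^-z^2}2\int_0^1s\,(\alpha^+-\alpha^-)\,ds+O(\ell^2)=-\kappa^-(V^+-V^-)+O(\ell^2).
\]
The jump of $\kappa V$ is $\kappa^-(V^+-V^-)+V^+(\kappa^+-\kappa^-)$. The terms containing $V^+-V^-$ cancel, leaving
\[
W^+-W^--V^+(\kappa^+-\kappa^-)=\Delta\phi(0,0)+O(\ell^2).
\]
Now use \eqref{red phi} and Lemma \ref{gauss}.
\end{proof}

\section{At fixed temperature}

\begin{thm}\label{jump}
Let $G$ be one of $W$, $\qm$ and $\xm$, as a function of $\tau$. As $\xi\downarrow0$,
\[
\Im G(\xi e^{i\pi})=c\,e^{-3A}\Big(\frac A\xi\Big)^{\nu}e^{-A/\xi}\Big(1+O\big(\xi^{1/2}|\log\xi|\big)\Big),
\]
where $(c,\nu)$ is respectively
\[
\Big(\sqrt\pi,\,-\frac12\Big),\qquad \Big(-\frac{\sqrt\pi}{3A^2},\,\frac72\Big),\qquad \Big(\frac{2\sqrt\pi}{15A^3},\,\frac{11}2\Big).
\]
\end{thm}

\begin{proof}
Write $z(\xi e^{i\pi})=z_1=z_0+ib$ with $z_0$ and $b$ real. By \eqref{z of tau}, $b=O(\xi^3)$ and
\begin{equation}\label{shift}
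\frac1{|z_0|}=\frac1\xi+3+O(\xi).
\end{equation}
The $+$ branches are holomorphic in a disc about $z_0$ of radius comparable to $\xi$. By Cauchy's estimate, on the segment from $z_0$ to $z_1$ we have $d\kappa/dz=-2+O(\xi)$, and the derivatives of $\xm$ and $V$ are bounded. We define $\epsilon$, $R$ and $\rho$ from $z_0$.

The number $\kappa(z_1)=(1+\xi)^2$ is real. Hence
\[
b=\tfrac12\Im\kappa^+(z_0)\,(1+O(\xi))=O(R^7\rho).
\]
It follows that
\[
\Im\qm(z_1)=(1+\xi)^2b,\qquad \Im\xm(z_1)=\Im\xm^+(z_0)+O(R^7\rho).
\]
By \eqref{envelope},
\[
W(z_1)=W^+(z_0)+V^+(z_0)\big(\kappa(z_1)-\kappa^+(z_0)\big)+O(b^2).
\]
Since $\Im V^+(z_0)=O(\ell)$, this gives
\[
\Im W(z_1)=\Im W^+(z_0)-V^+(z_0)\Im\kappa^+(z_0)+O(R^{20}\rho^2).
\]

Now insert Proposition \ref{fixed z}, with $\epsilon^2=|z_0|$ and $R^2=2A/|z_0|$. In each case the result is $c\,(A/|z_0|)^\nu e^{-A/|z_0|}$, with relative error $O(R^{-1}\log R)$. Equation \eqref{shift} produces the factor $e^{-3A}$.
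\end{proof}

\chapter{The radius of convergence}\label{radius}

Throughout this chapter $G$ is one of $W$, $\qm$ and $\xm$, and $c$ and $\nu$ are as in Theorem \ref{jump}. Write $J(\xi)=\Im G(\xi e^{i\pi})$.

By Theorem \ref{sector} we may apply Cauchy's formula to a small disc of radius $\xi_0$ cut along the negative axis. This gives
\begin{equation}\label{dispersion}
G(\tau)=H(\tau)-\frac1\pi\int_0^{\xi_0}\frac{J(\xi)}{\xi+\tau}\,d\xi ,
\end{equation}
where $H$, the contribution of the circle, is holomorphic for $|\tau|<\xi_0$.

\begin{prop}\label{coefficients}
The function $G$ is smooth on $[0,\xi_0)$, and its Taylor coefficients at $0$ satisfy
\[
G_n=(-1)^{n+1}\frac{c\,e^{-3A}}\pi\,A^{-n}\,\Gamma(n+\nu)\big(1+O(n^{-1/2}\log n)\big).
\]
\end{prop}

\begin{proof}
Since $J$ vanishes to infinite order at $0$, we may differentiate \eqref{dispersion} any number of times for $\tau\ge0$. This gives
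\[
G_n=H_n+\frac{(-1)^{n+1}}\pi\int_0^{\xi_0}J(\xi)\,\xi^{-n-1}d\xi .
\]
By Theorem \ref{jump}, with $r=A/\xi$, the integral is
\[
c\,e^{-3A}A^{-n}\int_{A/\xi_0}^\infty r^{n+\nu-1}e^{-r}\big(1+O(r^{-1/2}\log r)\big)\,dr .
\]
The range $r\le n/2$ contributes an exponentially small fraction of $\Gamma(n+\nu)$. On the remaining range the error factor is $1+O(n^{-1/2}\log n)$. The $H_n$ grow at most geometrically.
\end{proof}

\begin{prop}\label{borel}
The function $G$ is the Borel sum of its series, and $\widehat G$ extends holomorphically to $\C\setminus(-\infty,-A]$.
\end{prop}

\begin{proof}
From \eqref{dispersion},
\[
\widehat G(\zeta)=\widehat H(\zeta)-\frac1\pi\int_0^{\xi_0}J(\xi)\,e^{-\zeta/\xi}\,\frac{d\xi}\xi .
\]
By Theorem \ref{jump} the integral is holomorphic for $\Re\zeta>-A$ and bounded for $\zeta\ge0$. Fubini's theorem shows that its Laplace integral returns \eqref{dispersion}. This proves the first statement.

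It remains to continue $\widehat G$ to every direction $|\arg\zeta|<\pi$. The Laplace transform of $\widehat G$ is $G(1/p)/p$. By Theorem \ref{sector} this function is holomorphic and $O(|p|^{-2})$ for $|\arg p|<3\pi/2-4\delta$ and $|p|$ large.

For $|\vartheta|<\pi-5\delta$ let $\mathcal C_\vartheta$ consist of the two rays $\arg p=-\vartheta\pm(\pi/2+\delta)$, joined by an arc of large radius through $\arg p=-\vartheta$. Then
\[
\frac1{2\pi i}\int_{\mathcal C_\vartheta}e^{p\zeta}\,G(1/p)\,\frac{dp}p
\]
is holomorphic for $|\arg\zeta-\vartheta|<\delta$. For $\vartheta=0$ it equals $\widehat G$, by the inversion formula and Cauchy's theorem. For nearby values of $\vartheta$ the integrals agree on the overlap of their domains, again by Cauchy's theorem. Since $\delta$ is arbitrary we obtain all of $|\arg\zeta|<\pi$.
\end{proof}

We can now state the main result.

\begin{thm}\label{main thm}
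In the SK model in zero field, each of $F$, $\qm$ and $\xm$ is a smooth function of $\tau$ on an interval $[0,\tau_0)$ and is the Borel sum of its Taylor series. The Taylor coefficients satisfy \eqref{main}, with relative error $O(n^{-1/2}\log n)$, so the three series have radius of convergence zero. The three Borel transforms have radius of convergence exactly $\pi^2/8$. They are holomorphic in $\C\setminus(-\infty,-\pi^2/8]$ and singular at $-\pi^2/8$.
\end{thm}

\begin{proof}
Combine Propositions \ref{coefficients} and \ref{borel}, recalling that $F-W$ is holomorphic at $0$. The radius of convergence of the Borel transforms is $A$ by \eqref{main}. The only point of the circle $|\zeta|=A$ which lies on the cut is $-A$, so this point is singular.
\end{proof}

\begin{cor}
No function holomorphic near $\beta=1$ agrees with $F$ on an interval $(1,\beta_0)$.
\end{cor}

Multiplying a series by $\tau$ integrates its Borel transform. So the same conclusions hold for the free energy $-(1-\tau)F$ of \cite{CR}, whose coefficients are asymptotic to $-F_n$.

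\begin{example}
The first six coefficients of $\xm$ are given in \cite[(12)]{CR}. The last four compare with \eqref{main} as follows.
\begin{center}
\begin{tabular}{lrrrr}
$n$&3&4&5&6\\ \hline
$x_n$&$12$&$-69$&$498.6$&$-4108.8$\\
right hand side of \eqref{main}&$7.4$&$-51$&$392$&$-3339$\\
ratio&$1.62$&$1.35$&$1.27$&$1.23$
\end{tabular}
\end{center}
\end{example}

\chapter{The order parameter as a function of the overlap}\label{overlap}

In this last chapter $\beta>1$ is arbitrary and we make the overlap complex instead of the temperature. At an interior point of the support, the backward equation for $\Phi$ and the forward equation for the law of $X$ have both run for a positive time. Each of them is then analytic in time if its coefficient is, and a fixed point argument closes the circle.

\begin{thm}\label{analytic}
For every $\beta>1$ the function $x(q)=\mu_\beta([0,q])$ is real analytic on $(0,\qm)$.
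\end{thm}

\begin{proof}
By Theorem \ref{known}, on $(0,\qm)$ the function $x$ is smooth and $Q_{\mu_\beta}(q)=q$. Differentiating twice by It\^o's formula, as in \eqref{identities}, gives
\[
x(q)=\frac{\E\,\Phi_{yyy}(q,X_q)^2}{2\,\E\,\Phi_{yy}(q,X_q)^3}.
\]

Fix $q_0\in(0,\qm)$ and a small $h>0$. Put $q=q_0-h+2hs$ and $z=2h\beta^2$. Let $\alpha(s)=x(q)$ and $m(s)=\Phi_y(q,\cdot)$. Let $p(s)$ be the density of $X_q$, which exists since the drift is bounded. Write $m_1=m(1)$ and $p_0=p(0)$, and let $P_t$ act on the real line. For $0<s<1$ we have
\begin{equation}\label{system}
\begin{gathered}
m(s)=P_{1-s}m_1+\frac z2\int_s^1\alpha\,\partial_yP_{r-s}[m^2]\,dr,\qquad
p(s)=P_sp_0-z\int_0^s\alpha\,\partial_yP_{s-r}[mp]\,dr,\\
\alpha(s)=\frac{\int p(s)\,m_{yy}(s)^2\,dy}{2\int p(s)\,m_y(s)^3\,dy}.
\end{gathered}
\end{equation}
The first two are the Duhamel forms of the backward and forward equations.

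We regard $m_1$ and $p_0$ as data. The norms of $m_1$ in $C_b^2(\R)$ and of $p_0$ in $L^1(\R)$ are bounded independently of $h$. As $h\to0$,
\[
\int p_0\,(\partial_ym_1)^3\,dy\to c_0=\E\,\Phi_{yy}(q_0,X_{q_0})^3>0 .
\]

Let $\Lambda$ be the open rhombus $|\Im s|<\min(\Re s,1-\Re s)$. For $s\in\Lambda$ read the integrals in \eqref{system} along straight segments. Then $r$ stays in $\Lambda$, and every time $t$ at which $P_t$ is used has $|\arg t|<\pi/4$. In this sector $P_t$ is holomorphic in $t$. It satisfies \eqref{heat}, with $|t|$ in place of $t$, on both $C_b^2$ and $L^1$.

Let $\alpha$ be holomorphic on $\Lambda$ with $|\alpha|\le K$, where $K\ge1$. For $h$ small the first two equations of \eqref{system} can be solved by iteration, as in Lemma \ref{exist}. The solutions are holomorphic on $\Lambda$, with values in $C_b^2$ and $L^1$ respectively, and
\[
m(s)=P_{1-s}m_1+O(Kz^{1/2}),\qquad p(s)=P_sp_0+O(Kz^{1/2}).
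\]
They depend on $\alpha$ with Lipschitz constant $O(z^{1/2})$ in the supremum norm.

The kernel of $P_t$ is even, and $\|P_tf-f\|_\infty\le Cz^{1/2}\|f_y\|_\infty$. It follows that
\[
\int p(s)\,m_y(s)^3\,dy=\int p_0\,(\partial_ym_1)^3\,dy+O(Kz^{1/2}).
\]
So for $h$ small the denominator in \eqref{system} has modulus at least $c_0$, and the numerator is bounded by a constant $C_0$ independent of $K$. Choose $K=\max(1,C_0/c_0)$ and then $h$ small. The third equation of \eqref{system} now defines a contraction of the ball $|\alpha|\le K$. Hence \eqref{system} has a solution holomorphic on $\Lambda$.

The same estimates apply to continuous functions on the interval $(0,1)$, so there \eqref{system} has only one bounded solution with $|\alpha|\le K$. The true $\alpha$ is such a solution, and so is the restriction of the holomorphic one. Thus $x$ is analytic at $q_0$.
\end{proof}

\begin{cor}
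For every $\beta>1$ the order parameter $q(x)$ is real analytic on $(0,\xm)$ outside a discrete set. For $\beta$ close to $1$ it is real analytic on all of $(0,\xm)$.
\end{cor}

\begin{proof}
The function $x(q)$ is analytic and strictly increasing. So the zeros of its derivative are isolated, and away from them the inverse function is analytic. For $\beta$ close to $1$ there are no zeros, by Propositions \ref{fixed} and \ref{real}.
\end{proof}

The third conjecture of Crisanti and Rizzo is therefore false. The proof needs room on both sides of $q_0$, so it says nothing about the Taylor series of $q(x)$ at $x=0$ or at $x=\xm$. We leave the convergence of those two series open.

\end{document}
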